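\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\RM{{\mathbf R}}
\def\ZM{{\mathbf Z}}
\def\PP{{\mathcal P}}
\def\FF{{\mathcal F}}
\def\un{{\mathbf 1}}
\def\pl{\curvearrowleft}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\begin{document}

\title[The preLie exponential]{The preLie exponential and the sharp asymptotic order barrier for Runge--Kutta formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The characters of a right-handed Hopf algebra come with three basic operations: inversion, which is described by the forest formula, the logarithm and the exponential. We count the group products needed to obtain them to order $p$. For the first two the answer is $p$. For the third it is the least number $s(p)$ of stages of an explicit Runge--Kutta method of order $p$, for which the classical lower bounds are linear and the classical upper bounds quadratic.

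We prove the asymptotic formula $s(p)\sim\frac{\sqrt2}{3}\,p^{3/2}$. It remains true, with the same constant, for diagonally implicit methods and for methods with implicit blocks of size $o(\sqrt p)$. With dense output the constant becomes $2/3$.
\end{abstract}

\maketitle

\section*{Introduction}

Three tree expansions govern the group of characters of a right-handed polynomial Hopf algebra, that is, the group attached to a preLie algebra: those of the inverse, of the logarithm and of the exponential. For the inverse, F.~Menous and F.~Patras \cite{MP} extended Zimmermann's forest formula to all these Hopf algebras. Their formula is optimal in that each tree occurs once. The number of trees is exponential in the degree, however, and one may ask for formulas that are optimal in the number of operations performed. The natural operation is the convolution product with the given character. For the inverse and the logarithm, one product per degree is necessary and sufficient.

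For the exponential, the question is an old problem of numerical analysis. A formula made of such products and of linear combinations is an explicit Runge--Kutta method, and the products are its stages (see \cite{Br} for the dictionary with renormalization). The least number $s(p)$ of stages for order $p$ is known only for $p\le8$. J.C.~Butcher proved that $s(p)>p$ for $p\geq5$, that $s(p)-p$ tends to infinity, and that $s(p)\ge p+3$ for $p\ge8$ \cite{B65,B75,B85}. In the other direction, Gragg's extrapolation gives $s(p)\le p^2/4+1$ for even $p$ \cite{Gr,HNW}, and the general constructions of Cooper--Verner \cite{CV} and He--Huang \cite{HH} are quadratic too. We refer to M.~Stepanov's article \cite{St}, which proves $s(10)\le15$, for a recent account.

We solve this problem asymptotically:
$$\lim_{p\to\infty}\frac{s(p)}{p^{3/2}}=\frac{\sqrt2}{3}.$$
We also find the asymptotic cost of dense output, and the size that implicit blocks must reach before they are of any help. Both inequalities come from the relation $tJ-Jt=J^2$ between multiplication by $t$ and integration.

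Several classical ideas are used along the way: defect correction \cite{Ste}, transposition of Runge--Kutta methods \cite{ST}, the Legendre basis of the $W$-transformation \cite[IV.5]{HW}, and Kronecker's distinction between singular and regular pencils \cite{Ga}. The filtrations of Section~\ref{sec:low} are close relatives of those of \cite{Kh,St}.

The plan is the following. Section~\ref{sec:pl} defines the formulas and treats the inverse and the logarithm. Section~\ref{sec:jordan} extracts the order conditions that we need. Section~\ref{sec:main} states and illustrates the main theorem. Sections~\ref{sec:up} and~\ref{sec:low} reduce the upper and lower bounds to one lemma each, and the last section proves these two lemmas.

The ground field is $\RM$; the lower bounds hold, with the same proofs, over any field of characteristic zero. We write $\PP=\RM[t]$, and $\PP_n$ for the polynomials of degree at most $n$. Orthogonality in $\PP$ refers to $\int_0^1\phi\psi\,dt$. We write $\FF_n$ for the noncommutative polynomials of degree at most $n$ in two variables, and $\un$ for the column vector with all entries $1$.

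\section{PreLie algebras and Runge--Kutta formulas}\label{sec:pl}

Let $(L,\pl)$ be the free preLie algebra on one generator $x$, completed with respect to the degree. Its enveloping algebra is the polynomial coalgebra $S(L)$ with an associative product $\ast$, and $\pl$ extends to a right action of $S(L)$ on $L$ \cite{OG,MP}. The characters of the dual right-handed Hopf algebra are the group-like elements $e^y=\sum y^n/n!$, $y\in L$. One has
$$e^z\ast e^y=e^{\,y+z\pl e^y},\qquad \exp^\ast(x)=e^{W(x)},$$
where
$$W(x)=x+\frac1{2!}\,x\pl x+\frac1{3!}\,(x\pl x)\pl x+\cdots$$
is the preLie exponential \cite{AG}.

\begin{definition}
A Runge--Kutta formula with $s$ stages consists of an $s\times s$ matrix $A$ and a vector $b\in\RM^s$. Its value is $\sum b_ik_i$, where the stages $k_i\in L$ are the unique solution of
$$k_i=x\pl e^{\sum_ja_{ij}k_j}.$$
It is explicit if $A$ is strictly lower triangular. It has block size $\beta$ if $A$ is block lower triangular with diagonal blocks of size at most $\beta$. It computes a series to order $p$ if its value agrees with that series in degrees $\le p$.
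\end{definition}

Each stage of an explicit formula is thus one convolution product with left factor $e^x$.

\begin{proposition}
Let $e^y$ be the inverse of $e^x$. The least number of stages of an explicit formula computing $y$ to order $p$ is $p$. The same holds for $\log^\ast(e^x)$.
\end{proposition}

\begin{proof}
We have $y=-x\pl e^y$; the expansion of this equation in trees is the forest formula in dual form. Starting from $0$, each iteration gains one degree.

The logarithm is primitive, hence equal to its projection on $L$. To order $p$ it is therefore a linear combination of the projections $x_1,\dots,x_p$ of the powers $(e^x)^{\ast j}$, and $x_{j+1}=x_j+x\pl e^{x_j}$.

Conversely, send $x$ to $h$ in the associative algebra $h\RM[[h]]$, where $z\pl e^y=z+zy$. An explicit formula gives a polynomial of degree at most $s$, whereas $(1+h)^{-1}-1$ and $\log(1+h)$ have a nonzero term of degree $p$.
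\end{proof}

Polynomial vector fields form a preLie algebra for $f\pl g=f'g$. If $x$ is sent to $hf$, with $h$ a formal parameter, then $x\pl e^y$ becomes the Taylor expansion of $hf\circ(\mathrm{id}+y)$. At a point $y_0$ the stages become
$$k_i=hf\Big(y_0+\sum_ja_{ij}k_j\Big),$$
and $W(x)$ becomes $y(1)-y_0$, where $y'(t)=hf(y(t))$ and $y(0)=y_0$. Rooted trees form a basis of the free preLie algebra \cite{CL}, and the corresponding elementary differentials are linearly independent when the dimension is arbitrary \cite[II.2]{HNW}. Hence a formula computes $W$ to order $p$ exactly when it has \emph{order $p$} in the classical sense:
$$y(1)=y_0+\sum b_ik_i+O(h^{p+1})\quad\text{for all }f.$$

A \emph{continuous} formula of order $q$ (a method with dense output, see \cite{OZ}) has polynomial weights $b_i(t)$ such that $y(t)=y_0+\sum b_i(t)k_i+O(h^{q+1})$. The coefficient of $h^k$ in $y(t)$ is a multiple of $t^k$. Discarding monomials, we may and shall assume that $b_i(0)=0$ and $\deg b_i\le q$.

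\section{Toward the Jordan plane}\label{sec:jordan}

The \emph{nodes} of a formula are the entries $c_i$ of $A\un$. Let $C$ be the diagonal matrix of the nodes. On $\PP$, let $t$ denote multiplication by $t$, and put $J\phi=\int_0^t\phi$. The adjoint of $J$ is $J^*\phi=\int_t^1\phi$.

\begin{lemma}
A formula of order $p$ satisfies
\begin{equation}\label{oc}
b^Tu(C,A)\un=\int_0^1u(t,J)1\,dt\qquad(u\in\FF_{p-1}).
\end{equation}
A continuous formula of order $q$ satisfies
\begin{equation}\label{occ}
b(t)^Tu(C,A)\un=Ju(t,J)1\qquad(u\in\FF_{q-1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $u(t,J)=t^{j_r}J\cdots Jt^{j_0}$ be a word of length $n$. Apply the formula to the system
$$\tau'=h,\qquad z_0'=h\tau^{j_0},\qquad z_i'=h\tau^{j_i}z_{i-1}\quad(1\le i\le r)$$
with zero initial values. The exact value of $z_r$ is $h^{n+1}Ju(t,J)1$, and the computed one is $h^{n+1}b^Tu(C,A)\un$.
\end{proof}

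Integration by parts gives $tJ-Jt=J^2$. The algebra $B$ defined by two generators and this relation is called the Jordan plane. The monomials $t^iJ^j$ form a basis of $B$, and we let $B_d$ be the span of those with $i+j\le d$. One has
\begin{equation}\label{normal}
tJ^j=J^j(t+jJ).
\end{equation}
Hence $J^jB_d=B_dJ^j$, and $J^jz\equiv zJ^j$ modulo $BJ^{j+1}$ for all $z\in B$.

By (\ref{oc}), the pair $(C,A)$ has to imitate the pair $(t,J)$. The following fact prevents the imitation from being exact.

\begin{lemma}\label{square}
If two matrices satisfy $CA-AC=A^2$ and $C$ is diagonalizable, then $A^2=0$.
\end{lemma}

\begin{proof}
By induction $C^nA-AC^n=nAC^{n-1}A$. Thus $\phi(C)A-A\phi(C)=A\phi'(C)A$ for every polynomial $\phi$. Choose $\phi$ with $\phi=0$ and $\phi'=1$ on the spectrum of $C$.
\end{proof}

\section{The asymptotic order barrier}\label{sec:main}

Let $s(p)$, $d(p)$ and $s_\beta(p)$ be the least numbers of stages of a formula of order $p$ which is, respectively, explicit, explicit and continuous, or of block size $\beta\geq1$. The case $\beta=1$ is that of diagonally implicit methods, and $s_\beta(p)\le s(p)$.

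\begin{theorem}\label{main}
As $p\to\infty$,
$$s(p)\sim\frac{\sqrt2}{3}\,p^{3/2},\qquad d(p)\sim\frac23\,p^{3/2}.$$
If $\beta=o(\sqrt p)$, then $s_\beta(p)\sim\frac{\sqrt2}{3}\,p^{3/2}$ as well. For $1\le\beta\le p$, the ratio of $s_\beta(p)$ to $\min(p^{3/2},p^2/\beta)$ lies between two positive absolute constants.
\end{theorem}

The upper bounds for $s(p)$ and $d(p)$ are constructive and hold with an error $O(p^{5/4})$. The lower bounds use only (\ref{oc}), so they already apply to linear equations with variable coefficients. No assumption is made on the nodes, which may be repeated.

Before turning to the proof, we compare the leading term with the known values \cite{B85,St}:
$$\begin{array}{c|cccccccc|c}
p&1&2&3&4&5&6&7&8&10\\ \hline
s(p)&1&2&3&4&6&7&9&11&\le15\\
\frac{\sqrt2}{3}p^{3/2}&0.47&1.33&2.45&3.77&5.27&6.93&8.73&10.67&14.91
\end{array}$$
Rounding up the last line gives the previous one. Our arguments do not explain this agreement: they are asymptotic, and say nothing new about these small orders.

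The origin of the constant can be described informally. Between the first $k$ letters of a word and the remaining ones, a formula of order $p$ has to carry a space of polynomials of dimension
$$n_k=\min(k+1,p-k).$$
We shall see that moving a space of dimension $n$ forward by one degree costs asymptotically $\sqrt n$ stages. With $\delta$ stages per degree one can maintain $2\delta$ layers, of dimensions $1,2,\dots,\delta,\dots,2,1$, for a total of about $\delta^2$. Finally,
\begin{equation}\label{sum}
\sum_{k=0}^{p-1}\sqrt{n_k}=\frac{\sqrt2}{3}\,p^{3/2}+O(\sqrt p).
\end{equation}

\section{Models and defect correction}\label{sec:up}

This section proves the upper bounds of Theorem~\ref{main}.

\begin{definition}
An $(n,m)$-model of size $v$ consists of $v\times v$ matrices $C,A$, with $C$ diagonal, and of linear maps $\inn:\PP_{n-1}\to\RM^v$ and $\out:\RM^v\to\PP$, such that
$$\out\circ\, u(C,A)\circ\inn=u(t,J)\quad\text{on }\PP_{n-1},\qquad u\in\FF_m.$$
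It is explicit if $A$ is strictly lower triangular.
\end{definition}

No relation between $C$ and $A\un$ is required here. The first of our two main lemmas is proved in Section~\ref{sec:model}.

\begin{lemma}\label{model}
For $1\le m\le n$ there is an explicit $(n,m)$-model of size $m\sqrt n+O(n+m^2/\sqrt n)$.
\end{lemma}

Suppose that a continuous formula of order $q\geq1$ has been applied, with result $Y(t)=y_0+\sum b_i(t)k_i$. Call a vector, or a polynomial with vector coefficients, \emph{known} if it is a combination of the stages already computed, with coefficients independent of $f$ and $h$. Fix $n$ with $q<n\le2q+1$. Congruences in this section are modulo $h^{n+1}$.

The coefficient of $h^k$ in $Y$ has degree at most $k$, so that in $hf(Y)$ has degree less than $k$. Interpolation at $n$ points therefore yields, for $n$ stages, a known polynomial $F\equiv hf(Y)$ of degree less than $n$. The defect $R=F-Y'$ is known, has degree less than $n$, and is $O(h^{q+1})$. Put
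$$G(t)=hf'(y(t))=\sum_{k\ge1}h^kt^{k-1}G_k.$$
If $v=O(h^{q+1})$, Taylor's formula gives
\begin{equation}\label{query}
hf(Y(c)+v)-F(c)\equiv G(c)v\qquad(c\in\RM),
\end{equation}
because the quadratic terms are $O(h^{2q+3})$. So one stage applies $G(c)$ to a known vector $v=O(h^{q+1})$. The same expansion gives $(y-Y)'\equiv R+G(y-Y)$, whence
\begin{equation}\label{dyson}
y-Y\equiv J\sum_{j\ge0}(GJ)^jR.
\end{equation}

\begin{proposition}\label{advance}
Let $1\le m\le q$. Given a $(q+m,m)$-model of size $v$, a continuous formula of order $q$ extends to one of order $q+m$ with $q+m+v$ more stages. The new stages are explicit, or have block size $\beta$, if the matrix $A$ of the model has this property.
\end{proposition}

\begin{proof}
Take $n=q+m$ and compute $F$ and $R$. With the data of the model, introduce $v$ stages through
$$z_i=(\inn R)_i+hf\big(Y(c_i)+(Az)_i\big)-F(c_i).$$
The solution in power series is obtained by iteration from $0$, so $z=O(h^{q+1})$. By (\ref{query}), $z\equiv\sum_j(G(C)A)^j\inn R$. The term containing $G_{k_1}\cdots G_{k_j}$ involves a word in $C,A$ of length $k_1+\dots+k_j$, and it is negligible unless this length is less than $m$. Hence $\out z\equiv\sum_j(GJ)^jR$. By (\ref{dyson}), $Y+J\out z\equiv y$.
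\end{proof}

The second half of the order can be obtained by running the first half backwards.

\begin{proposition}\label{double}
One has $s(2q+1)\le2d(q)+2q+1$.
\end{proposition}

\begin{proof}
Let $(A,b(t))$ be an explicit continuous formula of order $q$ with $d(q)$ stages. Apply it, take $n=2q+1$, and compute $F$ and $R$. The vectors $\rho_i=\int_0^1R(1-t)b_i(t)\,dt$ are known. By (\ref{query}), $d(q)$ further explicit stages produce, in decreasing order of $i$, known vectors
$$z_i\equiv G(1-c_i)\Big(\rho_i+\sum_{j>i}a_{ji}z_j\Big).$$
In $\sum z_i$, the operator $h^{k_1+\dots+k_j}G_{k_1}\cdots G_{k_j}$ is applied to
$$\int_0^1R(1-t)\;b(t)^T(1-C)^{k_j-1}A\cdots A(1-C)^{k_1-1}\un\,dt.$$
Only the terms with $k_1+\dots+k_j\le q$ matter. For these, (\ref{occ}) and the substitution $t\mapsto1-t$, which exchanges $J$ and $J^*$, turn the integral into
$$\int_0^1R\cdot J^*t^{k_j-1}\cdots J^*t^{k_1-1}1\,dt=\int_0^1t^{k_1-1}J\cdots t^{k_j-1}JR\,dt.$$
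By (\ref{dyson}), $y(1)\equiv Y(1)+\int_0^1R+\sum z_i$.
\end{proof}

For large $q$, take $m=\lfloor q^{3/4}\rfloor$. Lemma~\ref{model} and Proposition~\ref{advance} give
$$d(q)-d(q-m)\le m\sqrt q+O(q)=\tfrac23\big(q^{3/2}-(q-m)^{3/2}\big)+O(q).$$
Since $q=O\big(q^{5/4}-(q-m)^{5/4}\big)$, induction yields $d(q)\le\frac23q^{3/2}+O(q^{5/4})$. Proposition~\ref{double} then gives
$$s(p)\le\frac{\sqrt2}{3}\,p^{3/2}+O(p^{5/4}).$$
It also shows that the lower bound for $d$ follows from that for $s$.

Implicit models are much easier to find. For $a\geq0$, identify $t^a\PP_{2m-1}$ with $\RM^{2m}$ by evaluation at $2m$ distinct nonzero points. Let $C$ be the diagonal matrix of these points, and let $A$ be $J$ followed by deletion of the term $t^{a+2m}$. Words of length at most $m$ act correctly on $t^a\PP_{m-1}$. The direct sum over $a=0,m,2m,\dots$, $a<n$, is an $(n,m)$-model of size at most $2(n+m)$ and block size $2m$. For $2\le\beta\le p$, Proposition~\ref{advance} thus raises the order from $q$ to $q+\min(q,\lfloor\beta/2\rfloor)$ with $O(q)$ stages. Hence $s_\beta(p)=O(p^2/\beta)$.

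\section{Births and deaths of stages}\label{sec:low}

We turn to the lower bounds. Let $K$ be a coordinate space, whose coordinates are called stages. Let $C$ be diagonal with entries $c_i$, and let $A$ have block size $\beta$.

\begin{definition}
A strip of length $r$ is a family of subspaces $Q_k\subset V_k\subset K$, $0\le k\le r$, such that, whenever the indices make sense,
$$V_k+CV_k+AV_k\subset V_{k+1},\qquad Q_k+CQ_k+AQ_k\subset Q_{k+1},$$
$$(CA-AC-A^2)V_k\subset Q_{k+2}.$$
\end{definition}

We put $N_k=V_k/Q_k$ and denote the strip by $N$. The identity, $C$ and $A$ induce maps $\iota,t,J:N_k\to N_{k+1}$, which form \emph{step $k$}. The map $\iota$ commutes with $t$ and $J$, and $tJ-Jt=J^2$. The \emph{cost} and the \emph{mass} of $N$ are
$$e(N)=\dim V_r/V_0+\dim Q_r/Q_0,\qquad\mu(N)=\min_k\dim N_k.$$
Its \emph{width} $w(N)$ is the largest dimension of the kernel or cokernel of $J$ at any step (zero if $r=0$). A strip can be restricted to any interval of degrees.

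A stage $i$ is a \emph{pivot} of a subspace if some vector of that subspace has its first nonzero coordinate at $i$. The number of pivots is the dimension. A stage is \emph{born} when it becomes a pivot of $V_k$, \emph{dies} when it becomes a pivot of $Q_k$, and is \emph{alive} in between. Births and deaths are called \emph{events}. Thus $\dim N_k$ counts the stages alive in degree $k$, and $e(N)$ counts the events.

Let $K^i$ consist of the vectors vanishing at all stages before $i$, and let $N^i_k$ be the image of $V_k\cap K^i$ in $N_k$. Then $N^i$ is stable under $\iota$ and $t$, and
\begin{equation}\label{lower}
(t-c_i\iota)N^i_k\subset N^{i+1}_{k+1}.
\end{equation}
Call $i$ a \emph{cut} if it begins a block of $A$ or follows the last stage. In that case $N^i$ is also stable under $J$. For cuts $i<i'$ and $T=[i,i')$, the images of $V_k\cap K^i$ and $Q_k\cap K^i$ in $K^i/K^{i'}$ form a strip $N^T=N^i/N^{i'}$. Its events are those of $N$ that lie in $T$.

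We shall use three elementary facts.

\smallskip
(F1) The kernel and cokernel of any power of $\iota$ have dimension at most $e(N)$. As $\iota$ commutes with $J$, both $\dim N_k$ and the rank of $J^j$ on $N_k$ vary with $k$ by at most $e(N)$. In particular $w(N)\le\dim\ker(J|N_k)+2e(N)$ for each step $k$.

(F2) A submodule $N'$, that is, a graded subspace stable under $\iota,t,J$, gives two strips $N'$ and $N/N'$: replace $V$, respectively $Q$, by the preimage of $N'$. Writing $g(N)=\dim N_r-\dim N_0$, we have
$$e(N')=e(N)-g(N/N'),\qquad e(N/N')=e(N)+g(N').$$
The width of each is at most $w(N)$ plus its own cost. Indeed, kernels do not grow in submodules and cokernels do not grow in quotients.

(F3) The spaces $V_{r-k}^\perp\subset Q_{r-k}^\perp$ form a strip for $(C,-A^T)$, with the stages in reverse order. This \emph{dual} strip has the same cost, mass and width.

\smallskip
The second main lemma says that, up to small errors, the mass is at most the width times the number of events per step. It is proved in Sections~\ref{sec:reg}--\ref{sec:width}.

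\begin{lemma}\label{width}
For every $\varepsilon>0$ there are positive integers $r,E,D$, independent of $\beta$, such that every strip of length $r$ and cost less than $E$ satisfies
$$\mu(N)\le(1+\varepsilon)\frac Er\,w(N)+D\beta.$$
\end{lemma}

Consider now a formula of order $p$ with $s$ stages and block size $\beta$. For $0\le k\le p-1$, put
$$V_k=\FF_k(C,A)\un,\qquad Q_k=\{v\in V_k:\ b^T\FF_{p-1-k}(C,A)v=0\}.$$
By (\ref{oc}) this is a strip, and its cost is at most $2s$. The linear forms $\phi\mapsto\int_0^1u(t,J)\phi$, $u\in\FF_j$, are exactly the scalar products with elements of $\PP_j$. So (\ref{oc}) identifies $N_k$ with $\PP_k/(\PP_k\cap\PP_{p-1-k}^\perp)$, compatibly with $t$ and $J$. It follows that
\begin{equation}\label{dims}
\dim N_k=n_k,\qquad\dim\ker(J|N_k)\le1.
\end{equation}
For the second assertion, note that $N_k$ embeds in the dual of $\PP_{p-1-k}$ and that $\ker J$ annihilates the hyperplane $J^*\PP_{p-2-k}$.

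Fix $\varepsilon$ and take $r,E,D$ from Lemma~\ref{width}. Implied constants now depend on $\varepsilon$ only. Restrict the strip to an interval of length $r$, let $e$ be the cost there, and put $z=\lfloor e/E\rfloor$. List the events by increasing stage, and remove the blocks containing those numbered $E,2E,\dots,zE$. There remain intervals of stages $T_0,\dots,T_z$, possibly empty, each with fewer than $E$ events.

Let $T_\alpha=[i,i')$ be nonempty. The preimage in $N^i_k$ of $\ker(J|N_k^{T_\alpha})$ is sent by $J$ into $N^{i'}_{k+1}$. Hence (\ref{dims}) gives
$$\dim\ker(J|N^{T_\alpha}_k)\le1+\dim N^{i'}_{k+1}-\dim N^{i'}_k.$$
At some step the right-hand side is at most $1+g(N^{i'})/r$. Now $g(N^{i'})$ is at most the number of events after $T_\alpha$, hence at most $(z+1-\alpha)E$. It also equals $g(N)-g(N/N^{i'})$, which is at most $r+(\alpha+1)E$. By (F1),
$$w(N^{T_\alpha})\le\frac Er\min(\alpha+1,z+1-\alpha)+O(1).$$
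These minima add up to at most $(z+2)^2/4$. Apply Lemma~\ref{width} to each $N^{T_\alpha}$ and add the at most $z\beta$ removed stages. For every degree $k$ of the interval, we get
\begin{equation}\label{key}
n_k\le(1+\varepsilon)\Big(\frac e{2r}\Big)^2+O\big(\beta(e+1)\big).
\end{equation}

In particular $e/2r\ge\sqrt{n_k/(1+\varepsilon)}-O(\beta)$. Divide $[0,p-1]$ into consecutive intervals of length $r$ and a shorter remainder. Their costs add up to at most $2s$, so (\ref{sum}) yields
$$s\ge\frac1{\sqrt{1+\varepsilon}}\cdot\frac{\sqrt2}{3}\,p^{3/2}-O(\beta p).$$
As $\varepsilon$ is arbitrary, this is the required lower bound when $\beta=o(\sqrt p)$.

For general $\beta$, take $\varepsilon=1$. On the intervals in the middle third of $[0,p-1]$, (\ref{key}) gives $\min(\sqrt p,p/\beta)=O(e+1)$. Summing, $\min(p^{3/2},p^2/\beta)=O(s+p)$, and $s\ge\max n_k\ge p/2$. Theorem~\ref{main} is thus reduced to Lemmas~\ref{model} and~\ref{width}.

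\section{Levels in modules over the Jordan plane}

Both remaining proofs cut a module into levels by means of the powers of $J$.

\subsection{Proof of Lemma \ref{model}}\label{sec:model}

We use the generators
$$\xi=4t-2-2J,\qquad\eta=4J$$
of $B$. They satisfy $\xi\eta-\eta\xi=\eta^2$, and the $\xi^i\eta^j$ with $i+j\le d$ form a basis of $B_d$. Let $X$ be the space with basis $e_\nu$, $\nu\in\frac12+\ZM$, and set
$$\xi e_\nu=e_{\nu+1}+e_{\nu-1},\qquad\eta e_\nu=\frac{e_{\nu+1}-e_{\nu-1}}{\nu}.$$
Direct computation gives
\begin{gather}
(\xi\eta-\eta\xi)e_\nu=\eta^2e_\nu=\frac{e_{\nu+2}}{\nu(\nu+1)}-\frac{2e_\nu}{\nu^2-1}+\frac{e_{\nu-2}}{\nu(\nu-1)},\notag\\
\omega e_\nu=\nu^2\eta^2e_\nu,\qquad\text{where }\omega=\xi^2-\eta\xi-4.\label{omega}
\end{gather}
In particular $X$ is a $B$-module. With the convention $P_{-1}=-P_0$, the Legendre polynomials of $[0,1]$ satisfy
$$(2k+1)(2t-1)P_k=(k+1)P_{k+1}+kP_{k-1},$$
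$$2(2k+1)JP_k=P_{k+1}-P_{k-1}.$$
Hence $e_{\pm(k+1/2)}\mapsto\pm P_k$ defines a morphism of $B$-modules $\pi:X\to\PP$.

The idea is to find a vector that generates a long segment of $X$ and satisfies two relations of low degree, up to terms at the ends of the segment.

\smallskip
\emph{The vector and its relations.} Let $M$ be the least positive integer with $4(M-1)^2\ge n+4m+5$. Put
$$\nu_-=-4M-2m-\tfrac12,\qquad\nu_+=\nu_-+4M^2,$$
$$\nu_a=\nu_-+2M(2a+1),\qquad\chi=\sum_{a=0}^{M-1}(-1)^ae_{\nu_a}.$$
Let $X_d$ be spanned by the $e_\nu$ with $\nu$ at distance at most $d$ from $\nu_-$ or $\nu_+$. Then $B_1X_d\subset X_{d+1}$. By the choice of $M$, the space $X_{4M+m}$ involves no $e_\nu$ with $-m<\nu<n+m$.

Let $\Theta$ be the Chebyshev polynomial defined by $\Theta(z+z^{-1})=z^{2M}+z^{-2M}$. Since $\Theta(\xi)e_\nu=e_{\nu+2M}+e_{\nu-2M}$, a telescoping sum gives
$$\Theta(\xi)\chi=e_{\nu_-}\pm e_{\nu_+}\in X_0.$$

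Define $\omega_j\in B_2$ by $\omega_j\eta^j=\eta^j\omega$. For a polynomial $\phi(z)=\sum_{i\le M}\phi_iz^i$, put
$$[\phi]=\sum_i\phi_i\,\eta^{2(M-i)}\omega_{2i-2}\cdots\omega_2\omega_0\in B_{2M}.$$
By (\ref{omega}), $[\phi]e_\nu=\phi(\nu^2)\eta^{2M}e_\nu$. So $\Omega=[\prod_a(z-\nu_a^2)]$ satisfies
$$\Omega\chi=0,\qquad\Omega\equiv(\xi^2-4)^M\pmod{B\eta}.$$

\smallskip
\emph{Generation.} The $\nu_a^2$ are distinct, since $\nu_a+\nu_{a'}$ is an odd integer. Lagrange interpolation therefore gives $\eta^{2M}e_{\nu_a}\in B_{2M}\chi$ for each $a$. We have $2e_{\nu\pm1}=(\xi\pm\nu\eta)e_\nu$ and $\eta^{2M}B_{2M}=B_{2M}\eta^{2M}$. Hence $\eta^{2M}e_\nu\in B_{4M}\chi$ for $\nu_-\le\nu\le\nu_+$. This vector is a nonzero multiple of $e_{\nu+2M}$ plus a combination of $e_{\nu-2M},\dots,e_{\nu+2M-1}$. By induction on $\nu$,
\begin{equation}\label{gen}
e_\nu\in B_{4M}\chi+X_{2M}\qquad(\nu_-\le\nu\le\nu_+).
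\end{equation}

\smallskip
\emph{The matrices.} Put $H=4M+m+1$. The polynomial $\Theta$ has $2M$ simple roots, all in $(-2,2)$. Choose distinct small positive numbers $\varepsilon_0,\dots,\varepsilon_{H-1}$ such that the same is true of each
$$\Theta_j=\Theta+\varepsilon_j(\xi^2-4)^M.$$
As $\Theta(\pm2)\ne0$, no two of the $\Theta_j$ have a common root. The elements $R_j=\eta^j(\Theta(\xi)+\varepsilon_j\Omega)$ satisfy
$$R_j\in B_{2M+j},\qquad R_j\equiv\Theta_j(\xi)\eta^j\pmod{B\eta^{j+1}},\qquad R_j\chi\in X_j.$$
By triangularity, the three families
$$\xi^i\eta^j\ \ (i<2M,\ j<H),\qquad\xi^iR_j\ \ (j<H),\qquad\xi^i\eta^j\ \ (j\ge H)$$
form a basis of $B$, which contains a basis of each $B_d$ and of each $B\eta^j$. Let $K$ be the span of the first family, and $\pr:B\to K$ the projection along the other two. Then
\begin{equation}\label{pr}
\pr z\in B_d\quad\text{and}\quad(z-\pr z)\chi\in X_d\qquad(z\in B_d,\ d<H).
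\end{equation}

Define $Cv=\pr(tv)$ and $Av=\pr(Jv)$ on $K$, and filter $K$ by the subspaces $K\cap B\eta^j$. The map $A$ sends each of them into the next one, and $C$ preserves them. The $j$-th quotient is $\RM[\xi]/(\Theta_j)$. Since $t=(2\xi+\eta+4)/8$, the map $C$ acts on it as multiplication by $(\xi+2)/4$. The eigenvalues of $C$ are therefore real and pairwise distinct. In an eigenbasis ordered by increasing $j$, the matrix $C$ is diagonal and $A$ is strictly lower triangular.

\smallskip
\emph{Input and output.} For $0\le k<n$, use (\ref{gen}) and (\ref{pr}) to choose $\inn P_k\in K\cap B_{4M}$ with $(\inn P_k)\chi\equiv e_{k+1/2}$ modulo $X_{4M}$. Let $u$ be a word of length $l\le m$. By (\ref{pr}) and induction on $l$, the element $u(C,A)\inn P_k$ lies in $B_{4M+l}$, and
$$\big(u(C,A)\inn P_k\big)\chi\equiv u(t,J)e_{k+1/2}\pmod{X_{4M+l}}.$$
The vector $u(t,J)e_{k+1/2}$ involves only indices in $(-m,n+m)$. Define $\out v$ by deleting from $v\chi$ the terms with other indices and then applying $\pi$. This gives an explicit $(n,m)$-model.

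Its size is $2M(4M+m+1)$, and $2M=\sqrt n+O(1+m/\sqrt n)$. The lemma follows. \qed

\subsection{Regular strips}\label{sec:reg}

We prove Lemma~\ref{width} in increasing generality. For $\ell\ge1$, put $\theta=\lceil\sqrt\ell\,\rceil$ and $\kappa=3\theta$.

\begin{lemma}\label{regular}
Let $N$ be a strip of length $3\ell$ and width $w$ on which $J^\ell=0$. Assume that, for some scalar $\lambda$, the map $u=t-\lambda\iota$ is bijective at every step. Step $0$ then has as many births as deaths, say $\sigma$, and
$$\dim N_0\le(2\sigma+\kappa)w+\sigma(\ell\sigma+\ell\beta+1).$$
\end{lemma}

\begin{proof}
Let $E_c$ be the kernel of $t-c\iota$ on $N_0$, and $\Sigma=\{c:E_c\ne0\}$. We count separately the stages whose node lies in $\Sigma$ and the others.

\smallskip
\emph{The spectrum.} For $c\ne\lambda$, call a vector \emph{$c$-primary} if it lies in the generalized eigenspace of $u^{-1}\iota$ for the eigenvalue $1/(c-\lambda)$. This is the case if it is killed by a power of $t-c\iota$. The primary subspaces for distinct $c$ are independent, and $\iota$ maps $c$-primary vectors injectively to $c$-primary vectors. For $x\in E_c$, (\ref{normal}) gives
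\begin{equation}\label{ladder}
(t-c\iota)J^jx=jJ^{j+1}x,
\end{equation}
so all the $J^jx$ are $c$-primary. If $x\neq0$ and $J^jx$ is the last nonzero one, then $\iota^{\ell-1-j}J^jx$ is a nonzero $c$-primary vector of $\ker(J|N_{\ell-1})$. Hence $|\Sigma|\le w$.

Put $E_\Sigma=\bigoplus_cE_c$, and consider the map
$$E_\Sigma^{\,\theta}\to N_{\theta-1},\qquad(x_j)_{0\le j<\theta}\mapsto\sum_j\iota^{\theta-1-j}J^jx_j.$$
Its kernel splits according to $c$. Let $(x_j)$ be in the kernel, with all $x_j\in E_c$. Applying $J^{\theta-1-i}(t-c\iota)^i$ and using (\ref{ladder}), we get
$$\sum_jj(j+1)\cdots(j+i-1)\;\iota^{\theta-1-j}J^{j+\theta-1}x_j=0\qquad(0\le i<\theta).$$
This is an invertible system of Vandermonde type. Thus $J^{j+\theta-1}x_j=0$, and every $x_j$ lies in $\ker J^{2\theta}$. The kernel of our map has therefore dimension at most $2\theta^2w$. Its target has dimension $\dim N_0\le\ell w\le\theta^2w$. Hence $\dim E_\Sigma\le\kappa w$.

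\smallskip
\emph{Nodes in $\Sigma$.} Let $I_c$ be the set of stages with node $c$ that are alive in degree $0$. The vectors of $V_0$ vanishing at all pivots of $V_0$ outside $I_c$ form a space of dimension $|I_c|$. Its pivots lie in $I_c$, so it meets $Q_0$ trivially. The matrix $C-c$ sends it into the space of vectors of $V_1$ vanishing at all pivots of $V_0$, which has dimension $\sigma$. Therefore $|I_c|\le\sigma+\dim E_c$, and
\begin{equation}\label{persistent}
\sum_{c\in\Sigma}|I_c|\le(\sigma+\kappa)w.
\end{equation}

\smallskip
\emph{The levels.} In degrees $0$ and $1$, let $Z^j=\ker J^j$, and $\Lambda^j=Z^{j+1}/Z^j$ for $0\le j<\ell$. By (\ref{normal}), $u$ injects $Z^j_0$ into $Z^j_1$ and $J^jN_0$ into $J^jN_1$. As $\dim N_0=\dim N_1$, both injections are bijective. So $u:\Lambda^j_0\to\Lambda^j_1$ is bijective. By block triangularity, so is $t-c\iota$ for $c\notin\Sigma$. Moreover $J^j$ embeds $\Lambda^j_0$ in $\ker J$, so $\dim\Lambda^j_0\le w$.

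Let $a_j(i)$ and $a_j(i)+\rho_j(i)$ be the dimensions, in degrees $0$ and $1$, of the image of $N^i\cap Z^{j+1}$ in $\Lambda^j$. Injectivity of $u$ gives $\rho_j(i)\ge0$, and
$$\sum_j\rho_j(i)=\dim N^i_1-\dim N^i_0\le\sigma.$$
If $i$ is a cut, the injection $J:\Lambda^{j+1}_0\to\Lambda^j_1$ shows that $a_{j+1}(i)\le a_j(i)+\rho_j(i)$. Comparing an arbitrary $i$ with the next cut, we obtain
\begin{equation}\label{drop}
a_{j'}(i)\ge a_j(i)-\sigma-\beta\qquad(j'<j).
\end{equation}

\smallskip
\emph{Nodes outside $\Sigma$.} Run through the stages in decreasing order, passing from $N^{i+1}$ to $N^i$, and keep $\rho_j(i)$ tokens on level $j$. At the start there are none. A stage alive only in degree $1$ creates a token, and a stage alive only in degree $0$ removes one. There are at most $\sigma$ stages of each kind. A stage alive in neither degree changes nothing.

Let $i$ be alive in both degrees. It adds a dimension to one level $j$ in degree $0$, namely the least $j$ with $N^i_0\cap Z_0^{j+1}\not\subset N_0^{i+1}$. Likewise it adds a dimension to one level $j'$ in degree $1$. Since $\iota$ is bijective on $N^i/N^{i+1}$, we have $j'\le j$. If $j'<j$, a token moves from level $j$ to level $j'$.

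Suppose that $c_i\notin\Sigma$. Then $t-c_i\iota$ is injective on $\Lambda^j_0$, and (\ref{lower}) gives
$$a_j(i+1)+1=a_j(i)\le a_j(i+1)+\rho_j(i+1).$$
So level $j$ holds a token just before stage $i$ is added. Charge $i$ to such a token, choosing the one that moves if $j'<j$.

Define the height of a token on level $j$ to be the current value of $a_j$. It lies between $0$ and $w$. Each charge raises it by one, before the possible move. It decreases only at a move, and then by at most $\sigma+\beta$, by (\ref{drop}). A token moves fewer than $\ell$ times, so it receives at most $w+\ell(\sigma+\beta)$ charges.

There are at most $\sigma$ tokens. Adding their charges, the stages counted in (\ref{persistent}), and the at most $\sigma$ stages alive only in degree $0$, we obtain the lemma.
\end{proof}

\subsection{Nilpotent strips}

We now remove the regularity assumption. When the pencil $t-\lambda\iota$ is singular, we shall take off at most $w$ dimensions and save one event per step.

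\begin{lemma}\label{nilp}
For all integers $\ell\ge1$ and $m\ge0$ there is an integer $\gamma\geq0$ with the following property. For each $r$ there is a constant $D=D(\ell,m,r)$ such that every strip of length $r$ with
$$J^\ell=0,\qquad\mu(N)>(m+\kappa)w(N)+D\beta$$
has cost at least $mr-\gamma$.
\end{lemma}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being trivial. Let $\gamma'$ be the constant for $m-1$. We may assume $e(N)<mr$. Implied constants depend on $\ell,m,r$ only. We take $D$ large compared with them and with the $D(\ell,m-1,r')$, $r'\le r$.

Replace $N$ by the submodule generated by $N_0$, and then divide by the largest submodule that vanishes in degree $r$. By (F1) and (F2), the cost does not increase, the mass drops by $O(1)$ and the width grows by at most $O(1)$. So we may assume that $N$ and its dual are both generated in degree $0$. Write $w=w(N)$.

Call a step \emph{deficient} if there is no scalar $\lambda$ for which $t-\lambda\iota$ is surjective at that step. At any other step it is surjective for all but finitely many $\lambda$.

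\smallskip
\emph{Claim. If step $k$ is deficient and $0\le k'\le k-\ell$, the cost on $[0,k']$ is at least $mk'-\gamma'$.}

\smallskip
One of the quotients $J^jN/J^{j+1}N$, $j<\ell$, is deficient at step $k$. By (\ref{normal}), $J^j$ maps $\Lambda=N/JN$ onto this quotient, compatibly with $\iota$ and $t$. So $\Lambda$ is deficient at step $n=k-j$. Regard $\lambda$ as an indeterminate, take a vector in the left kernel of $t-\lambda\iota$, and clear denominators. This gives a nonzero linear map $\phi:\Lambda_{n+1}\to\RM[\lambda]$ with $\phi(tx)=\lambda\phi(\iota x)$ for $x\in\Lambda_n$.

For $i\le n+1$, put $\phi_i=\phi\circ\iota^{n+1-i}$ on $\Lambda_i$, and let $I_i$ be its image. Then $\phi_{i+1}\iota=\phi_i$ and $\phi_{i+1}t=\lambda\phi_i$. As $\Lambda$ is generated in degree $0$,
$$I_{i+1}=I_i+\lambda I_i.$$
Hence $I_0\ne0$, and the dimensions of the $I_i$ increase strictly. They are at most $w$, since $\dim\Lambda_i\le w$ for $i\ge1$.

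On $[0,k']$, the kernels of the maps $N_i\to I_i$ form a submodule $N'$. Its mass is at least $\mu(N)-w$ and its width is at most $w+O(1)$. By induction its cost is at least $(m-1)k'-\gamma'$. By (F2), the cost of $N$ on $[0,k']$ exceeds that of $N'$ by at least $k'$. This proves the claim.

\smallskip
Let $k_1$ be the last deficient step, or $0$ if there is none. Let $k_2$ be the first step at which $t-\lambda\iota$ is injective for no $\lambda$, or $r$ if there is none. Consider the intervals
$$[0,k_1-\ell]\qquad\text{and}\qquad[\max(k_1,k_2)+\ell+1,\ r].$$
By the claim and its dual, each of them, if nonempty, costs at least $m$ times its length minus $\gamma'$.

If $k_1<k\le k_2-3\ell$, Lemma~\ref{regular} applies on $[k,k+3\ell]$. Since $D$ is large, it shows that step $k$ has at least $m$ events. These steps and the two intervals do not overlap, and they account for all but at most $5\ell+1$ steps. So we may take $\gamma=2\gamma'+m(5\ell+1)$.
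\end{proof}

\subsection{Proof of Lemma \ref{width}}\label{sec:width}

Choose $m\geq1$ so large that $\kappa\le\varepsilon m/2$ for $\ell=10m+2$. Let $\gamma$ be given by Lemma~\ref{nilp}. Then choose $r\ge2\ell$ so large that $E=m(r-\ell)-\gamma$ satisfies
$$m+\kappa\le(1+\varepsilon)E/r.$$
Implied constants now depend only on $\varepsilon$. Let $N$ be a strip of length $r$ and cost less than $E$.

We first show that $J^\ell$ has rank $O(\beta)$. The interval $[0,r/2]$ contains at least $r/5$ non-overlapping intervals $[k,k+2]$. One of them has at most $5m$ events. These events lie in at most $5m$ blocks, and the other stages form at most $5m+1$ intervals bounded by cuts.

Let $T=[i,i')$ be one of these intervals. The subspaces defining $N^T$ are the same in degrees $k,k+1,k+2$. They are thus invariant under the matrices induced by $C$ and $A$. On their quotient, $C$ is diagonalizable and $CA-AC=A^2$. By Lemma~\ref{square}, $J^2N^i_k\subset N^{i'}_{k+2}$.

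Let $\varrho(i,j)$ be the rank of $J^j$ on $N^i_k$. Since $\iota^2N^{i'}_k$ has codimension at most $5m$ in $N^{i'}_{k+2}$,
$$\varrho(i,j+2)\le\varrho(i',j)+5m.$$
If $[i,i')$ is instead a single block, then $\varrho(i,j)\le\varrho(i',j)+\beta$. Chaining these inequalities shows that $J^\ell$ has rank $O(\beta)$ on $N_k$. By (F1), the same holds in every degree where $J^\ell$ is defined.

Consider the quotient $N/J^\ell N$ on $[\ell,r]$ and the submodule $\ker J^\ell$ on $[0,r-\ell]$. Both have length $r-\ell$, are killed by $J^\ell$, and have mass at least $\mu(N)-O(\beta)$. Put
$$\Delta=\operatorname{rank}(J^\ell|N_{r-\ell})-\operatorname{rank}(J^\ell|N_0).$$
By (F2), their costs are at most $e(N)+\Delta$ and $e(N)-\Delta$ respectively. One of the two has therefore cost less than $E=m(r-\ell)-\gamma$, and width at most $w(N)+E$. Applying Lemma~\ref{nilp} to it, we get
$$\mu(N)\le(m+\kappa)w(N)+O(\beta)\le(1+\varepsilon)\frac Er\,w(N)+O(\beta).$$
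This proves Lemma~\ref{width}, and with it Theorem~\ref{main}. \qed

\end{document}
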